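\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\newtheorem*{citedtheorem}{Theorem}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}

\newcommand\name[1]{\textsc{#1}}
\newcommand\CM{Cohen-Mac\-au\-lay}
\newcommand\BS{Brian\c{c}on-Skoda}
\newcommand\cA{\mathcal A}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cO{\mathcal O}
\newcommand\CC{\mathbb C}
\newcommand\PP{\mathbb P}
\newcommand\QQ{\mathbb Q}
\newcommand\m{\mathfrak m}
\newcommand\n{\mathfrak n}
\newcommand\p{\mathfrak p}
\newcommand\RG{\mathbf R\Gamma}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Proj{Proj}
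\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Frac{Frac}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\height{ht}

\title[Big Cohen-Macaulay algebras without reduction modulo $p$]{Canonical Big Cohen-Macaulay Algebras without Reduction Modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every excellent domain containing $\QQ$ a balanced big \CM\ algebra that involves no choices, commutes with localization and is strictly functorial for injective homomorphisms. Neither the construction nor the proof leaves characteristic zero. This algebra detects rational singularities, whereas an arbitrary big \CM\ algebra need not: the cone over the Fermat cubic surface is not BCM-rational.
\end{abstract}

\maketitle

\section{Introduction}

An algebra $B$ over a Noetherian local ring $(R,\m)$ is a \emph{balanced big \CM\ algebra} if $\m B\neq B$ and every system of parameters of $R$ is a regular sequence on $B$. After \name{Hochster} had found big \CM\ modules in equal characteristic \cite{Ho}, \name{Hochster} and \name{Huneke} proved that the absolute integral closure $R^+$ of an excellent local domain of characteristic $p$ is such an algebra, and they deduced existence in characteristic zero \cite{HH92,HH95}. In \cite{Sch}, \name{Schoutens} gave a direct construction for local domains essentially of finite type over $\CC$. His algebra $\mathcal B(R)$ is an ultraproduct of absolute integral closures. It is \emph{weakly functorial}, meaning that each homomorphism $R\to S$ extends in some way to $\mathcal B(R)\to\mathcal B(S)$. \name{Aschenbrenner} and \name{Schoutens} extended the method to all Noetherian local $\QQ$-algebras \cite{AS}; see also \cite{DRG,Ya}. Mixed characteristic was settled by \name{Andr\'e} \cite{An18,An20}, and \name{Bhatt} showed that there the $p$-adic completion of $R^+$ will do \cite{Bh}.

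In characteristic zero, these results leave several things to be desired. The algebra $\mathcal B(R)$ is canonical only after one fixes an ultrafilter and an isomorphism of $\CC$ with an ultraproduct of fields. It does not commute with localization (see \cite[\S2 and \S5]{Sch}). Furthermore, as is pointed out in the introduction of \cite{EMRS}, every known construction passes through positive or mixed characteristic. What methods in characteristic zero have produced is a \CM\ \emph{complex}, namely $\RG(Y,\cO_Y)$ for a resolution $Y$ of $\Spec R$. This is due to \name{Roberts} \cite{Ro80} and, for excellent rings, to \name{Murayama} \cite{Mu}.

In this paper we pass from that complex to a ring. On the space of valuation rings of the fraction field of $R$, we kill all higher cohomology of the structure sheaf by adjoining variables. The point is that this can be done using only torsors under tensor products of tangent bundles and hyperplane bundles of projective spaces. These bundles are positive enough for Kodaira-type vanishing to survive each step, so that no depth is lost. We call the resulting ring of sections the \emph{canonical hull} $\cC(R)$.

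\begin{mainthm}\label{T:A}
To every domain $R$ containing $\QQ$ one can attach, without any choices, a normal domain $\cC(R)\supseteq R$ with the following properties.
\begin{enumerate}
\item If $R$ is excellent, then $\cC(R)_\p$ is a balanced big \CM\ $R_\p$-algebra for every prime $\p$ of $R$. So is $\cC(R')_\p$ for every integral extension domain $R'$ of $R$, for instance $R'=R^+$.
\item $\cC(\Sigma^{-1}R)=\Sigma^{-1}\cC(R)$ for every multiplicative set $\Sigma\subseteq R\setminus\{0\}$.
\item $\cC$ is a functor on domains and injective homomorphisms, and the inclusion $R\to\cC(R)$ is natural.
\item Every homomorphism of domains $R\to S$ extends to $\cC(R^+)\to\cC(S^+)$.
\end{enumerate}
The proof does not use rings of positive or mixed characteristic.
\end{mainthm}

Thus $R\mapsto\cC(R^+)$ has all the properties listed in the main theorem \cite[Theorem 2.4]{Sch}. In addition, every integral excellent $\QQ$-scheme now carries a canonical quasi-coherent sheaf of big \CM\ algebras, on which its automorphism group acts. We prove in fact that $\cC$ is a functor with respect to places (Theorem~\ref{T:functor}). No construction can be a functor with respect to all homomorphisms (Proposition~\ref{P:nofunctor}).

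The hull satisfies the \BS\ Theorem without any finiteness assumption on the ring.

\begin{mainthm}\label{T:B}
Let $I$ be an ideal with $n$ generators in a domain $R\supseteq\QQ$. For all $l\geq0$, the integral closure of $I^{n+l}\cC(R)$ lies in $I^{l+1}\cC(R)$.
\end{mainthm}

Hence, on excellent domains, $I\mapsto I\cC(R^+)\cap R$ is a closure operation that has the usual properties of tight closure and commutes with localization. The closure operations of \cite{EMRS} that are known to commute with localization are defined by a complex rather than by an algebra. Next, \name{Schoutens}' description of rational singularities, whose proof uses \name{Hara}'s theorem on reduction modulo $p$, holds for the hull of any excellent local domain.

\begin{mainthm}\label{T:C}
An excellent local domain $R\supseteq\QQ$ has rational singularities if and only if $\mathbf x\cC(R)\cap R=\mathbf xR$ for one, or equivalently for every, system of parameters $\mathbf x$.
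\end{mainthm}

\name{Ma} and \name{Schwede} call an excellent \CM\ local ring of dimension $d$ \emph{BCM-rational} if $H^d_\m(R)\to H^d_\m(B)$ is injective for \emph{every} big \CM\ algebra $B$. They show that in characteristic $p$ this is the same as F-rationality. In characteristic zero, the question has been whether it is the same as having rational singularities; see \cite[\S3]{MS} and \cite[\S9]{Ya}. Our method shows that it is not.

\begin{mainthm}\label{T:D}
Let $\Phi\in\CC[x,y,z]$ be a cubic form and let $R$ be the local ring at the origin of the hypersurface $t^3=\Phi$. There is a balanced big \CM\ $R$-algebra $B$ with $t^2\in(x,y,z)B$. In particular, the rational singularities $t^3=x^3+y^3+z^3$ and $t^3=xyz$ are not BCM-rational.
\end{mainthm}

It follows that in characteristic zero two big \CM\ algebras need not map to a common third one (Corollary~\ref{C:nocommon}), in contrast with \name{Dietz}'s theorem in characteristic $p$ \cite{Di}. The last section gives the analogue for $\cC(R^+)$ of the regularity criterion in \cite{Sch}, without the hypothesis of an isolated singularity.

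Several ingredients are borrowed. Adjoining solutions of equations and passing to a limit is \name{Hochster}'s method of modifications \cite{Ho,HH95}, and the view of such adjunctions as torsors is \name{Brenner}'s \cite{Br}. Vanishing theorems on spaces of valuations appear in \cite{Mu}. Theorem~\ref{T:D} was suggested by \name{Roberts}' example on solid closure \cite{Ro94}. In the direction opposite to ours, \name{Schwede} \cite{Schw} starts from a weakly functorial big \CM\ algebra and shows that it receives a map from $\RG(Y,\cO_Y)$.

\subsection*{Remark on the base ring}
From now on all rings contain $\QQ$. For an arbitrary Noetherian local ring $R$, one gets a canonical balanced big \CM\ algebra by taking the product of the rings $\cC(\widehat R/\mathfrak q)$ over the primes $\mathfrak q$ with $\dim\widehat R/\mathfrak q=\dim R$. We do not claim that the hull is local or absolutely integrally closed, as $\mathcal B(R)$ is.

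\section{Big \CM\ algebras}

\subsection{Zariski-Riemann spaces}\label{s:ZR}
Fix a field $K$, and let $Z=Z_K$ be the set of valuation rings of $K$ containing $\QQ$. For a subring $R\subseteq K$, let $Z(R)$ consist of those that contain $R$. The sets $Z(R)$ with $R$ finitely generated over $\QQ$ form a basis for a topology on $Z$. The generizations of a point $V$ are the rings $W\supseteq V$, and $K$ is the generic point. The structure sheaf $\cO$ is the subsheaf of the constant sheaf $K$ whose stalk at $V$ is $V$. We give each $Z(R)$ the induced topology, and we restrict sheaves to it without changing notation.

A \emph{model} over a Noetherian subring $R$ is an integral projective $R$-scheme $Y$ together with a dominant $R$-morphism $\Spec K\to Y$. We use the following standard facts.
\begin{itemize}
\item[(Z1)] The spaces $Z(R)$ are spectral and the inclusions among them are quasi-compact. If $R$ is Noetherian, then the locally ringed space $Z(R)$ is the cofiltered limit of the models over $R$. (See \cite[Chapter VI, \S17]{ZS}, and pass to the limit over finitely generated field extensions.)
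\item[(Z2)] On a spectral space, cohomology commutes with filtered colimits of sheaves. If $X$ is a cofiltered limit of spectral spaces $X_i$ along quasi-compact maps, and $\cG$ is the colimit of the inverse images of a compatible system of sheaves $\cG_i$, then $H^q(X,\cG)=\varinjlim H^q(X_i,\cG_i)$ \cite[Tags 01FF and 0A37]{St}.
\end{itemize}

A point $a=(f_0:\dots:f_n)\in\PP^n(K)$, where $n\geq1$, defines a morphism $Z\to\PP^n_\QQ$. Let $L_a$ and $T_a$ be the pullbacks of $\cO(1)$ and of the tangent bundle. Then $L_a\cong\sum f_i\cO\subseteq K$, and we have the locally split Euler sequence
\begin{equation}\label{eq:euler}
0\to\cO\xrightarrow{(f_0,\dots,f_n)}L_a^{\oplus(n+1)}\to T_a\to0.
\end{equation}

Say that an $\cO$-module $\cG$ \emph{localizes} if $\cG_V\otimes_VW\to\cG_W$ is bijective for all $V\subseteq W$ in $Z$. Vector bundles localize, and the property passes to tensor products, colimits, direct summands and extensions. For a subring $S\subseteq K$, let $S\cO$ be the $\cO$-submodule of $K$ generated by $S$.

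\begin{lemma}\label{L:ZR}
Let $\cG$ be an $\cO$-module that localizes.
\begin{enumerate}
\item\label{i:res} For subrings $R\subseteq S\subseteq K$ and all $q$, there is a natural isomorphism
\[
H^q(Z(S),\cG)\cong H^q(Z(R),\cG\otimes S\cO).
\]
In particular, $H^q(Z(\Sigma^{-1}R),\cG)=\Sigma^{-1}H^q(Z(R),\cG)$ for every multiplicative set $\Sigma\subseteq R\setminus\{0\}$.
\item\label{i:shift} If $q\geq1$, then each $\eta\in H^q(Z,\cG)$ lies, for a suitable point $a$, in the image of the connecting map $H^{q-1}(Z,\cG\otimes T_a)\to H^q(Z,\cG)$ given by \eqref{eq:euler}.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $j\colon Z(S)\to Z(R)$ be the inclusion. Take $V\in Z(R)$ and let $W=SV$ be the valuation ring generated by $S$ and $V$. The quasi-compact open neighborhoods of $V$ have intersection $Z(V)$, and $Z(V)\cap Z(S)=Z(W)$. By (Z2), the stalk of $R^qj_*\cG$ at $V$ is therefore $H^q(Z(W),\cG)$. Every neighborhood of $W$ contains $Z(W)$, so taking sections over $Z(W)$ is the same as taking the stalk at $W$. Hence this group is zero for $q>0$, and for $q=0$ it is $\cG_W=\cG_V\otimes_VSV$. This shows that $\mathbf Rj_*\cG=\cG\otimes S\cO$, and the isomorphism follows. If $S=\Sigma^{-1}R$, then on $Z(R)$ the sheaf $S\cO$ is the directed union of the $s^{-1}\cO$ with $s\in\Sigma$, and we apply (Z2). This proves \eqref{i:res}.

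The class $\eta$ vanishes on each member of some finite cover of $Z$ by quasi-compact open sets. By (Z1), this cover comes from an open cover of a model over $\QQ$. Refine the latter by the non-vanishing loci of finitely many nonzero sections of a single ample line bundle. We obtain a point $b=(f_0:\dots:f_n)$, with all $f_i\neq0$, such that $\eta$ vanishes on each $Z(S_i)$, where $S_i=\QQ[f_0/f_i,\dots,f_n/f_i]$. Now $S_i\cO$ is the increasing union of the sheaves $f_i^{-N}L_b^N$. By \eqref{i:res} and (Z2), there is an $N\geq1$ such that $f_i^N\eta=0$ in $H^q(Z,\cG\otimes L_b^N)$ for all $i$. The point $a=(f_0^N:\dots:f_n^N)$ then has the required property.
\end{proof}

\subsection{Positive and negative sheaves}\label{s:neg}
A \emph{word} $w$ is a finite sequence of symbols of the form $L_a$ or $T_a$, where the points $a$ may lie in different projective spaces. Let $F_w$ be the tensor product of the corresponding bundles; the empty word gives $\cO$. We call the bundles $F_w$ \emph{positive}. The class of \emph{negative} $\cO$-modules is the smallest class that contains all duals $F_w^\vee$ and is closed under direct summands, extensions and filtered colimits.

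Negative modules are flat and they localize, since these properties are preserved by the three operations. A direct sum of negative modules is negative. So is a tensor product of two of them. Indeed, for a flat module $\cE$, the class of all $\cE'$ with $\cE\otimes\cE'$ negative is closed under the three operations; apply this first with $\cE=F_w^\vee$, and then with $\cE$ an arbitrary negative module. Finally, symmetric powers of a negative module are negative, because over $\QQ$ they are direct summands of tensor powers.

Besides resolution of singularities for excellent $\QQ$-schemes \cite{Te}, we need one deep result. For varieties it is a case of Kawamata-Viehweg vanishing, and the general statement is deduced from that case by a limit argument in characteristic zero.

\begin{citedtheorem}[{\name{Murayama} \cite[Theorem B(i)]{Mu}}]
Let $A$ be a Noetherian domain containing $\QQ$ that has a dualizing complex. Let $X\to\Spec A$ be proper and surjective, with $X$ integral and regular. If $M$ is a relatively semi-ample and relatively big line bundle on $X$, then $H^q(X,\omega_X\otimes M)=0$ for all $q>0$.
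\end{citedtheorem}

For a sheaf $\cG$ of modules over a local ring $(R,\m)$ on a space $X$, we write $H^i_\m(X,\cG)$ for the local cohomology of the complex $\RG(X,\cG)$. These groups fit into long exact sequences. They also satisfy (Z2), by the spectral sequence with terms $H^p_\m(H^q(X,\cG))$.

\begin{proposition}\label{P:depth}
Let $(R,\m)$ be an excellent local subring of $K$ of dimension $d$, with $K$ algebraic over $\Frac R$. Then $H^i_\m(Z(R),\cE)=0$ for all $i<d$ and all negative $\cE$. Moreover, $H^i_\m(Y,\cO_Y)=0$ for all $i<d$ and every regular model $Y$ over $R$.
\end{proposition}
\begin{proof}
The modules $\cE$ with the stated vanishing are closed under summands, extensions and filtered colimits. So we may assume that $\cE=F_w^\vee$. By resolution of singularities, the regular models $Y$ on which every point occurring in $w$ defines a morphism to projective space are cofinal. On $\PP^n$, the bundle $T(-1)$ is globally generated and has determinant $\cO(1)$. Hence $F_w$ is the pullback of a bundle on $Y$ of the form
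\[
F=M\otimes\bigotimes_{k=1}^r(Q_k\otimes\det Q_k),
\]
where $M$ is a globally generated line bundle and $Q_k$ is a globally generated bundle of rank $n_k\geq1$. By (Z1) and (Z2), both assertions will follow once we show that
\begin{equation}\label{eq:van}
H^i_\m(Y,F^\vee)=0\qquad(i<d)
\end{equation}
for every regular model $Y$ and every bundle $F$ of this form.

These groups do not change under base change to $\widehat R$. Since $R$ is excellent, $Y\times_R\widehat R$ is regular and $\widehat R$ is equidimensional. By flatness, each component of $Y\times_R\widehat R$ is generically finite and surjective over $\Spec\widehat R/\mathfrak q$ for some minimal prime $\mathfrak q$. We may thus assume that $R$ is a complete local domain of dimension $d$, and that $Y$ is integral and regular, and is projective, surjective and generically finite over $R$. By local duality and Grothendieck duality, the group in \eqref{eq:van} is then Matlis dual to $H^{d-i}(Y,\omega_Y\otimes F)$.

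We now argue as in the proof of \name{Griffiths}' vanishing theorem \cite[\S7.3]{La}. Let
\[
\pi\colon X=\PP(Q_1)\times_Y\dots\times_Y\PP(Q_r)\to Y
\]
be the product of the bundles of rank one quotients. The line bundle
\[
M'=\pi^*M\otimes\cO(n_1+1,\dots,n_r+1)
\]
is globally generated, and it is ample on the generic fiber of $X\to\Spec R$. We have
\[
\omega_X\otimes M'=\pi^*\Bigl(\omega_Y\otimes M\otimes\bigotimes_k\det Q_k\Bigr)\otimes\cO(1,\dots,1),
\]
so that $\mathbf R\pi_*(\omega_X\otimes M')=\omega_Y\otimes F$. The vanishing theorem, applied to $X$ and $M'$, gives $H^q(Y,\omega_Y\otimes F)=0$ for $q>0$.
\end{proof}

\subsection{The canonical hull $\cC(\cdot)$}\label{s:hull}
Let $\cA$ be an $\cO$-algebra. Let $D(\cA)$ be the set of all triples $(w,a,\zeta)$, where $w$ is a word, $a$ is a $K$-point of a projective space, and $\zeta\in\Gamma(Z,\cA\otimes F_w\otimes T_a)$. For each triple, tensor \eqref{eq:euler} with $F_w$ and dualize. The direct sum over $D(\cA)$ is an exact sequence
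\begin{equation}\label{eq:sum}
0\to\cH\to\cG\to\cF\to0,
\end{equation}
in which
\[
\cH=\bigoplus(F_w\otimes T_a)^\vee,\qquad
\cG=\bigoplus\bigl(F_w\otimes L_a^{\oplus(n+1)}\bigr)^\vee,\qquad
\cF=\bigoplus F_w^\vee.
\]
The sections $\zeta$ together define an $\cO$-linear map $\cH\to\cA$. Put
\[
\cA'=\cA\otimes_{\Sym\cH}\Sym\cG.
\]
The map $\cG\to\cA'$ extends $\cH\to\cA$. In other words, each $\zeta$ lifts to a global section of $\cA'\otimes F_w\otimes L_a^{\oplus(n+1)}$. Now define
\[
\cC_0=\cO,\qquad \cC_{m+1}=(\cC_m)',\qquad \cC=\varinjlim\cC_m.
\]
This sheaf depends only on $K$, and we write $\cC^K$ when the field matters. For a domain $R$ with fraction field $K$, the \emph{canonical hull} of $R$ is
\[
\cC(R)=\Gamma(Z(R),\cC^K).
\]

\begin{proposition}\label{P:sheaf}
The sheaf $\cC$ has the following properties.
\begin{enumerate}
\item\label{i:poly} Each stalk $\cC_V$ is a polynomial ring over $V$, in some set of variables.
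\item\label{i:neg} The modules $\cC$ and $\cC/\cO$ are negative.
\item\label{i:acyc} $H^q(Z(R),\cC\otimes F)=0$ for every subring $R\subseteq K$, every positive bundle $F$ and every $q>0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The stalk $\cF_V$ is free, so \eqref{eq:sum} splits at $V$. Hence $\cA'_V\cong\cA_V\otimes_V\Sym\cF_V$ is a polynomial ring over $\cA_V$, and \eqref{i:poly} follows.

Filter $\cA'$ by the images of $\cA\otimes\Sym^{\leq k}\cG$. The $k$-th graded piece is naturally a quotient of $\cA\otimes\Sym^k\cF$, and the description of the stalks shows that it equals this sheaf. The module $\cF$ is negative. So if $\cA$ is negative, then by \ref{s:neg} all graded pieces are negative, and hence so are $\cA'$ and $\cA'/\cA$. Induction on $m$ and passage to the colimit give \eqref{i:neg}. In particular, each $\cC\otimes F$ localizes.

We prove \eqref{i:acyc} first on $Z=Z(\QQ)$, by induction on $q$ and for all $F$ at once. By Lemma~\ref{L:ZR}\eqref{i:shift}, a class $\eta\in H^q(Z,\cC\otimes F)$ is the image of some $\zeta\in H^{q-1}(Z,\cC\otimes F\otimes T_a)$. If $q=1$, then by (Z2) the section $\zeta$ comes from $\cC_m\otimes F\otimes T_a$ for some $m$. It therefore lifts to a global section of $\cC_{m+1}\otimes F\otimes L_a^{\oplus(n+1)}$, and so $\eta=0$. If $q>1$, then $\zeta=0$ by induction, because $F\otimes T_a$ is positive.

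For general $R$, the sheaf $R\cO$ is the directed union of the sheaves $\cO+f_1\cO+\dots+f_n\cO$ with $f_i\in R$. Each of these is isomorphic to some $L_a$. So the assertion follows from the case just treated, by Lemma~\ref{L:ZR}\eqref{i:res} and (Z2).
\end{proof}

The next criterion is known (see \cite[Corollary 2.8]{Bh}); we include the short proof.

\begin{lemma}\label{L:crit}
Let $(R,\m)$ be a catenary equidimensional Noetherian local ring and $B$ an $R$-algebra with $\m B\neq B$. If $H^i_\p(B_\p)=0$ for all primes $\p$ and all $i<\height\p$, then $B$ is a balanced big \CM\ algebra.
\end{lemma}
\begin{proof}
Let $x_1,\dots,x_d$ be a system of parameters and put $B_j=B/(x_1,\dots,x_j)B$. Suppose, for some $j<d$, that $H^i_\p((B_j)_\p)=0$ for all $\p$ and all $i<\height\p-j$. Then every associated prime of $B_j$ has height at most $j$. Such a prime contains $x_1,\dots,x_j$, so it cannot contain $x_{j+1}$. Hence $x_{j+1}$ is a nonzerodivisor on $B_j$. The long exact sequence now gives the same vanishing with $j+1$ in place of $j$, and we conclude by induction.
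\end{proof}

We can now prove the first half of Theorem~\ref{T:A}.

\begin{theorem}\label{T:BCM}
For every domain $R$, the ring $\cC(R)$ is a normal domain containing $R$, and $\cC(\Sigma^{-1}R)=\Sigma^{-1}\cC(R)$ for every multiplicative set $\Sigma\subseteq R\setminus\{0\}$. If $R$ is excellent and $R\subseteq R'$ is an integral extension of domains, then $\cC(R')_\p$ is a balanced big \CM\ $R_\p$-algebra for every prime $\p$ of $R$.
\end{theorem}
\begin{proof}
Since $\cC$ is flat and localizes, each stalk $\cC_V$ embeds in the generic stalk $\cC_V\otimes_VK$. Therefore
\begin{equation}\label{eq:cap}
\cC(R)=\bigcap_{V\in Z(R)}\cC_V.
\end{equation}
By Proposition~\ref{P:sheaf}\eqref{i:poly}, this is an intersection of normal domains that contain $R$ and have a common fraction field. The statement on localization is Lemma~\ref{L:ZR}\eqref{i:res}.

For the last assertion, take $K=\Frac R'$ and $B=\cC(R')$. Valuation rings are integrally closed, so $Z(R')=Z(R)$. By Lemma~\ref{L:ZR}\eqref{i:res} and Proposition~\ref{P:sheaf}\eqref{i:acyc},
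\begin{equation}\label{eq:derived}
B_\p=\RG(Z(R_\p),\cC)
\end{equation}
for every prime $\p$ of $R$. As $\cC$ is negative, Proposition~\ref{P:depth} gives $H^i_\p(B_\p)=0$ for $i<\height\p$. Next, let $V$ be a valuation ring of $K$ dominating $R_\p$. Then $B_\p$ maps to the polynomial ring $\cC_V$ over $V$, in which $\p$ generates a proper ideal. So $\p B_\p\neq B_\p$, and Lemma~\ref{L:crit} applies.
\end{proof}

\section{Properties of $\cC(R)$}

A \emph{place} from a field $K$ to a field $K'$ is a homomorphism $\varphi\colon W\to K'$, where $W\in Z_K$, whose kernel is the maximal ideal of $W$. By a place from a domain $R$ to a domain $S$ we mean a place between their fraction fields with $R\subseteq W$ and $\varphi(R)\subseteq S$. Places can be composed. The injective homomorphisms $R\to S$ correspond to the places with $W=K$. The following result therefore completes the proof of Theorem~\ref{T:A}.

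\begin{theorem}\label{T:functor}
The canonical hull is a functor on the category of domains and places, and $R\to\cC(R)$ is natural. Every homomorphism of domains $R\to S$ extends to a homomorphism $\cC(R^+)\to\cC(S^+)$.
\end{theorem}
\begin{proof}
A place $\varphi\colon W\to K'$ from $K$ to $K'$ gives a map $g\colon Z_{K'}\to Z_K$, sending $V$ to $\varphi^{-1}(V)$. The preimage of $Z(\QQ[f])$ is $Z(\QQ[\varphi(f)])$ if $f\in W$, and is empty otherwise. So $g$ is continuous, and the local homomorphisms $\varphi^{-1}(V)\to V$ make it a morphism of locally ringed spaces.

Given $a\in\PP^n(K)$, scale its coordinates so that all lie in $W$ and one is a unit, and apply $\varphi$. We get a well-defined point $\varphi(a)\in\PP^n(K')$. The associated morphism $Z_{K'}\to\PP^n_\QQ$ is the composite of $g$ with the morphism defined by $a$. Hence $g^*$ carries the Euler sequence of $a$ canonically to that of $\varphi(a)$. Likewise, it carries $F_w$ to $F_{\varphi(w)}$, where $\varphi$ acts on words letter by letter.

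Suppose that an algebra map $g^*\cC^K_m\to\cC^{K'}_m$ has been defined; for $m=0$ we take the canonical one. Sending $(w,a,\zeta)$ to $\varphi(w)$, $\varphi(a)$ and the image of $\zeta$ gives a map $D(\cC^K_m)\to D(\cC^{K'}_m)$. Summand by summand, we obtain a map from the pullback of \eqref{eq:sum} to the corresponding sequence for $K'$. It is compatible with the maps $\cH\to\cC_m$, so it induces $g^*\cC^K_{m+1}\to\cC^{K'}_{m+1}$. In the limit we get $g^*\cC^K\to\cC^{K'}$. Every step respects identities and composition of places. If $\varphi$ is a place from $R$ to $S$, then $g$ maps $Z(S)$ into $Z(R)$, and taking sections gives a homomorphism $\cC(R)\to\cC(S)$ extending $\varphi|_R$.

Finally, $\Frac S^+$ is algebraically closed. By the extension theorem for places, any homomorphism $R\to S$ therefore extends to a place from $\Frac R^+$ to $\Frac S^+$. By integrality, this is a place from $R^+$ to $S^+$.
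\end{proof}

So the only choice in the weak functoriality of $\cC(R^+)$ is that of a place. The next example shows that some choice is unavoidable.

\begin{proposition}\label{P:nofunctor}
There is a commutative square of local homomorphisms between local domains essentially of finite type over $\CC$ that does not extend to a commutative square of balanced big \CM\ algebras.
\end{proposition}
\begin{proof}
For $i=0,1$, let $S_i$ be the local ring of $\CC[x,y]$ at the point $(i,0)$. Let $\m$ be the Jacobson radical of the semilocal ring $S=S_0\cap S_1$. Then $R=\CC+\m$ is the local ring of the plane with the two points identified, and $S/R\cong R/\m$. The two composites $R\to S_i\to\CC$ agree.

Suppose that this square extends to a commutative square $B\to B_i\to B'$ of balanced big \CM\ algebras. Since $\dim R=2$, we have $\Ext^1_R(R/\m,B)=0$. So $R\to B$ extends to an $R$-linear map $\psi\colon S\to B$. The composite of $\psi$ with $B\to B_i$ agrees on $R$ with the structure map $S\to B_i$. As $yS\subseteq R$ and $y$ is a nonzerodivisor on $B_i$, the two maps are equal. Hence the image of $\psi(x)$ in $B'$ equals $i$, both for $i=0$ and for $i=1$. This contradicts $B'\neq0$.
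\end{proof}

\section{Rational Singularities}

Let $(R,\m)$ be an excellent local domain of dimension $d$, and let $Y\to\Spec R$ be a projective resolution of singularities. One says that $R$ has \emph{rational singularities} if $R\to\RG(Y,\cO_Y)$ is a quasi-isomorphism. Theorem~\ref{T:C} is the case $R'=R$ of the following result.

\begin{theorem}\label{T:rat}
Let $R\subseteq R'$ be an integral extension of domains and put $B=\cC(R')$. The maps from $H^d_\m(R)$ to $H^d_\m(B)$ and to $H^d_\m(Y,\cO_Y)$ have the same kernel. Moreover, the following are equivalent.
\begin{enumerate}
\item\label{r:rat} $R$ has rational singularities.
\item\label{r:inj} $R$ is \CM\ and $H^d_\m(R)\to H^d_\m(B)$ is injective.
\item\label{r:all} $\mathbf xB\cap R=\mathbf xR$ for every system of parameters $\mathbf x$.
\item\label{r:one} $\mathbf xB\cap R=\mathbf xR$ for some system of parameters $\mathbf x$.
\end{enumerate}
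\end{theorem}
\begin{proof}
Take $K=\Frac R'$. By \eqref{eq:derived}, the map to $H^d_\m(B)$ factors as
\[
H^d_\m(R)\to H^d_\m(Y,\cO_Y)\xrightarrow{\alpha}H^d_\m(Z(R),\cO)\xrightarrow{\beta}H^d_\m(Z(R),\cC)=H^d_\m(B).
\]
Since $\cC/\cO$ is negative, Proposition~\ref{P:depth} shows that $\beta$ is injective. For $\alpha$ we use a standard trace argument (compare \cite[Theorem 2.12]{Bh12}). Let $h\colon Y'\to Y$ be a morphism of models. As $Y$ is regular, $\mathbf Rh_*\cO_{Y'}$ is a perfect complex. Multiplication followed by the trace gives a map $\mathbf Rh_*\cO_{Y'}\to\cO_Y$ whose restriction to $\cO_Y$ is multiplication by the degree of $h$. So $\cO_Y\to\mathbf Rh_*\cO_{Y'}$ splits, and $\alpha$ is injective by (Z1) and (Z2). This proves the first assertion.

The equivalence of \eqref{r:rat} and \eqref{r:inj} is now \name{Kempf}'s criterion, whose proof we recall. Let $E$ be the cone of $R\to\RG(Y,\cO_Y)$. The fiber of $Y$ over a prime of height $s\geq1$ has dimension less than $s$, so the support of $H^q(E)$ has dimension at most $d-1-q$. Hence $H^i_\m(E)=0$ for $i\geq d$. For $i<d$, Proposition~\ref{P:depth} identifies $H^i_\m(E)$ with the kernel of $H^{i+1}_\m(R)\to H^{i+1}_\m(Y,\cO_Y)$, and the target is zero if $i+1<d$. Thus \eqref{r:inj} says that all local cohomology of $E$ vanishes. As $E$ has bounded, finitely generated cohomology, this means that $E=0$.

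Suppose that $R$ is \CM\ and let $\mathbf x$ be a system of parameters. It is regular on $R$ and on $B$, so $R/\mathbf xR$ embeds in $H^d_\m(R)$ and $B/\mathbf xB$ embeds in $H^d_\m(B)$. The first embedding is essential. Hence $R/\mathbf xR\to B/\mathbf xB$ is injective exactly when $H^d_\m(R)\to H^d_\m(B)$ is.

It remains to see that \eqref{r:one} forces $R$ to be \CM. Let $\Psi$ be a form of degree $s$ over $R$ with $\Psi(\mathbf x)\in(\mathbf xR)^{s+1}$. Since $\mathbf x$ is quasi-regular on $B$, the coefficients of $\Psi$ lie in $\mathbf xB\cap R=\mathbf xR$. So $\mathbf x$ is quasi-regular, and therefore regular, on $R$.
\end{proof}

To prove Theorem~\ref{T:D}, we again kill cohomology by torsors, but we start from an algebra in which the desired relation has been forced. The first step holds in any characteristic.

\begin{proposition}\label{P:seed}
Let $G$ be a standard graded \CM\ algebra of dimension three over a field, with irrelevant ideal $\n$. Let $A$ be a nonzero, non-negatively graded $G$-algebra which is flat over $\Spec G\setminus\{\n\}$. If $H^1_\n(A)$ and $H^2_\n(A)$ vanish in negative degrees, then $A$ admits a $G$-algebra map to a balanced big \CM\ $G_\n$-algebra, provided that $A$ is not $\n$-torsion.
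\end{proposition}
\begin{proof}
Let $X=\Proj G$. Call a nonzero flat quasi-coherent $\cO_X$-algebra $\cA$ \emph{good} if
\[
H^0(X,\cA(j))=H^1(X,\cA(j))=0\qquad\text{for all }j<0.
\]
The sheaf associated to $A$ is good, by the usual comparison of sheaf cohomology with local cohomology.

Let $\cA$ be good, and let $\theta\in H^1(X,\cA(l))$ with $l\geq0$. Represent $\theta$ by a cocycle $(\theta_{ik})$ on an affine open cover $(U_i)$. On $U_i$ take the algebra $\Sym_{\cA}(\cA(-l))$, and let $\tau_i$ be the tautological section of its twist by $l$. Glue these algebras by the rule $\tau_i=\tau_k+\theta_{ik}$. We obtain an algebra $\cA_\theta\supseteq\cA$ in which $\theta$ becomes a coboundary. The filtration by degree in $\tau_i$ has graded pieces $\cA(-sl)$ with $s\geq0$. Since $l\geq0$, the algebra $\cA_\theta$ is again good.

Directed unions of good algebras are good. By transfinite induction, any good $\cA$ therefore embeds in a good algebra in which all classes of all the groups $H^1(X,\cA(l))$ vanish. Start with the sheaf associated to $A$, repeat this step countably often, and take the union. The result is a good algebra $\cA_\infty$ with $H^1(X,\cA_\infty(j))=0$ for all $j\in\mathbb Z$.

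The $A$-algebra $C=\bigoplus_jH^0(X,\cA_\infty(j))$ then satisfies $H^i_\n(C)=0$ for $i\leq2$. It is nonzero and non-negatively graded, so $\n C\neq C$. For a prime $\p\subsetneq\n$, the module $C_\p$ is flat over the \CM\ ring $G_\p$, so $H^i_\p(C_\p)=0$ for $i<\height\p$. By Lemma~\ref{L:crit}, $C\otimes_GG_\n$ is a balanced big \CM\ algebra.
\end{proof}

\subsection{Proof of Theorem~\ref{T:D}}
Put $P=\CC[x,y,z]$ and $G=P[t]/(t^3-\Phi)$, with irrelevant ideal $\n$. Let $\mathbf u=(u_1,u_2,u_3)$ be new variables and put
\[
e=u_1x+u_2y+u_3z,\qquad A=G[\mathbf u]/(t^2-e).
\]
Give all variables degree one. After inverting any one of $x$, $y$, $z$, the ring $A$ becomes a polynomial ring over the corresponding localization of $G$. So $A$ is flat away from $\n$ and is not $\n$-torsion. We verify the remaining hypothesis of Proposition~\ref{P:seed}.

The ideal $\n$ is the radical of $(x,y,z)G$. The ring $G[\mathbf u]$ is free over $P$, and $t^2-e$ is a nonzerodivisor on it. Hence $H^1_\n(A)=0$, and $H^2_\n(A)_j$ is the kernel of multiplication by $t^2-e$ on the part of degree $j-2$ of
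\[
H^3_\n(G[\mathbf u])=M\oplus tM\oplus t^2M,\qquad\text{where }M=H^3_{(x,y,z)}(P)[\mathbf u].
\]
In characteristic zero, $H^3_{(x,y,z)}(P)$ can be identified with $\CC[\xi_1,\xi_2,\xi_3]$, on which $x,y,z$ act as the partial derivatives. Forms of degree $p$ in the $\xi_i$ lie in degree $-3-p$. Thus $M=\CC[\xi_1,\xi_2,\xi_3,\mathbf u]$, and $e$ acts as $\sum u_i\,\partial/\partial\xi_i$.

This operator and $\sum\xi_i\,\partial/\partial u_i$ generate an action of $\mathfrak{sl}_2$ on $M$, with $e$ as the raising operator. A form of bidegree $(p,q)$ in $(\xi,\mathbf u)$ has weight $q-p$, which is its degree in $M$ plus three. The action preserves $p+q$, so $M$ is a direct sum of finite-dimensional representations. Consequently $e$ is injective on each weight space of weight at most $-1$, and $e^2$ is injective on each weight space of weight at most $-2$.

Now let $j<0$, and let $h=h_0+th_1+t^2h_2$ be an element of degree $j-2$ with $(t^2-e)h=0$. Comparing the coefficients of $t^2$, $t$ and $1$ gives
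\[
h_0=eh_2,\qquad eh_1=\Phi h_2,\qquad e^2h_2=eh_0=\Phi h_1.
\]
Here $h_1$ has weight $j\leq-1$ and $h_2$ has weight $j-1\leq-2$. The operators $e$ and $\Phi$ are homogeneous in $\mathbf u$, of degrees one and zero. If $h_1\neq0$, the second equation therefore shows that $h_2\neq0$ and $\deg_{\mathbf u}h_2\geq\deg_{\mathbf u}h_1+1$. If $h_2\neq0$, the third shows that $h_1\neq0$ and $\deg_{\mathbf u}h_1\geq\deg_{\mathbf u}h_2+2$. These inequalities are incompatible. So $h_1=h_2=0$, and hence $h=0$.

We have shown that $H^2_\n(A)$ vanishes in negative degrees. By Proposition~\ref{P:seed}, $A$ maps to a balanced big \CM\ algebra $B$ over $R=G_\n$, and $t^2\in(x,y,z)B$. On the other hand, $R/(x,y,z)R=\CC[t]/(t^3)$. So $t^2$ defines a nonzero class in $H^3_\n(R)$ that vanishes in $H^3_\n(B)$.

For $\Phi=x^3+y^3+z^3$, the ring $G$ is the anticanonical cone over a smooth cubic surface. For $\Phi=xyz$, it is the normal toric ring $\CC[\alpha^3,\beta^3,\gamma^3,\alpha\beta\gamma]$. Both have rational singularities.\qed

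\begin{corollary}\label{C:nocommon}
The local ring $R$ of $t^3=xyz$ at the origin has two balanced big \CM\ algebras, one of them module-finite, whose tensor product over $R$ maps to no big \CM\ $R$-algebra.
\end{corollary}
\begin{proof}
Let $B$ be as in Theorem~\ref{T:D}. Let $S$ be the local ring of $\CC[\alpha,\beta,\gamma]$ at the origin, made into a finite $R$-algebra by $(x,y,z,t)=(\alpha^3,\beta^3,\gamma^3,\alpha\beta\gamma)$. Suppose that $B\otimes_RS$ maps to a big \CM\ $R$-algebra $B'$. After completing $B'$, we may assume that it is balanced \cite[Corollary 8.5.3]{BH}. Then $\alpha^3,\beta^3,\gamma^3$ is a regular sequence on $B'$, and hence so is $\alpha,\beta,\gamma$. Therefore $(\alpha\beta\gamma)^2\notin(\alpha^3,\beta^3,\gamma^3)B'$. This contradicts $t^2\in(x,y,z)B$.
\end{proof}

\section{\BS\ Theorems}

For ideals of a Noetherian ring, containments like the one in Theorem~\ref{T:B} are known for any sufficiently functorial choice of big \CM\ algebras \cite{HH95,RVS}. For the hull they come directly from the construction, by a form of the argument with Skoda complexes in \cite[\S9.6]{La}.

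\subsection{Proof of Theorem~\ref{T:B}}
We may assume that $I=(f_1,\dots,f_n)$ is nonzero. Then $L=I\cO$ is an invertible ideal sheaf on $Z(R)$. For $m\geq0$, put
\[
J_m=\Gamma(Z(R),L^m\otimes\cC)=\bigcap_{V\in Z(R)}I^m\cC_V\subseteq\cC(R).
\]
Each $I^m\cC_V$ is a principal ideal in a normal domain, so it is integrally closed. Hence $J_m$ contains the integral closure of $I^m\cC(R)$. It is thus enough to show that $J_m=IJ_{m-1}$ for $m\geq n$, since then $J_{n+l}=I^{l+1}J_{n-1}$.

This is clear if $n=1$. For $n\geq2$, let $a=(f_1:\dots:f_n)$. The dual of \eqref{eq:euler} gives a locally split exact sequence
\[
0\to T_a^\vee\otimes L^m\to(L^{m-1})^{\oplus n}\xrightarrow{(f_1,\dots,f_n)}L^m\to0.
\]
The bundle $T_a$ has rank $n-1$ and determinant $L^n$. So the first term is isomorphic to $\bigwedge^{n-2}T_a\otimes L^{m-n}$, which is a direct summand of a positive bundle. Tensor the sequence with $\cC$ and apply Proposition~\ref{P:sheaf}\eqref{i:acyc}. We find that $J_{m-1}^{\oplus n}\to J_m$ is surjective.\qed

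\subsection{$\cC$-closure}
For an ideal $I$ in an excellent domain $R$, put $I^{\cC}=I\cC(R^+)\cap R$. This closure operation is persistent by Theorem~\ref{T:functor}, captures colons of parameters by Theorem~\ref{T:BCM}, and has the \BS\ property by Theorem~\ref{T:B}. In a regular ring every ideal is closed, since a balanced big \CM\ algebra over a regular local ring is faithfully flat. Finally, $(\Sigma^{-1}R)^+=\Sigma^{-1}R^+$, so Theorem~\ref{T:BCM} gives
\[
(\Sigma^{-1}I)^{\cC}=\Sigma^{-1}(I^{\cC}).
\]
This is the property that was missing for the closure defined by $\mathcal B(R)$ in \cite[\S5]{Sch}. We do not decide whether that closure has it too.

\section{Regularity and Betti numbers}

In \cite[\S6]{Sch}, the criterion below is proved for $\mathcal B(R)$ when $R$ has an isolated singularity or dimension at most two. For $R^+$ in characteristic $p$, the general case is due to \name{Aberbach} and \name{Li} \cite{AL}. The idea of the proof, which is to find a $k$-vector space of finite flat dimension over a large algebra, comes from \cite{BIM,MSK}.

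\begin{theorem}
An excellent local domain $(R,\m)$ with residue field $k$ is regular if and only if $\Tor^R_1(\cC(R^+),k)=0$.
\end{theorem}
\begin{proof}
Put $B=\cC(R^+)$. If $R$ is regular, then $B$ is flat. Conversely, suppose that $\Tor_1^R(B,k)=0$. We may assume that $d=\dim R\geq1$. Let $\mathbf x=(x_1,\dots,x_d)$ be a system of parameters and put $\bar R=R/\mathbf xR$. The group $\Tor_1^{\bar R}(B/\mathbf xB,k)$ is a quotient of $\Tor_1^R(B,k)$. So the nonzero module $B/\mathbf xB$ is free over the Artinian ring $\bar R$. In particular $\mathbf xB\cap R=\mathbf xR$, and $R$ is \CM\ by Theorem~\ref{T:rat}. As $\mathbf x$ is regular on both $R$ and $B$, we get
\[
\Tor_i^R(B,k)=\Tor_i^{\bar R}(B/\mathbf xB,k)=0\qquad(i>0).
\]

Choose $c\geq1$ with $\m^c\subseteq\mathbf xR$, and choose $y_i\in R^+$ with $y_i^{cd}=x_i$. Let $J=(y_1,\dots,y_d)R^+$. For $r\in\m$ we have $r^c\in(J^d)^c$, so $r$ is integral over $J^d$. Theorem~\ref{T:B}, applied to the ring $R^+$, shows that $\m\subseteq JB$. The sequence $y_1,\dots,y_d$ is regular on $B$ because $\mathbf x$ is. Hence $B/JB$ is a nonzero $k$-vector space, and the Koszul complex is a resolution of it of length $d$ by finite sums of copies of $B$. It follows that $\Tor_{d+1}^R(B/JB,k)=0$. Therefore $\Tor^R_{d+1}(k,k)=0$, and $R$ is regular.
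\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} I. Aberbach and J. Li, \emph{Asymptotic vanishing conditions which force regularity in local rings of prime characteristic}, Math. Res. Lett. \textbf{15} (2008).

\bibitem{An18} Y. Andr\'e, \emph{La conjecture du facteur direct}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{127} (2018).

\bibitem{An20} Y. Andr\'e, \emph{Weak functoriality of Cohen-Macaulay algebras}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem{AS} M. Aschenbrenner and H. Schoutens, \emph{Lefschetz extensions, tight closure and big Cohen-Macaulay algebras}, Israel J. Math. \textbf{161} (2007).

\bibitem{Bh12} B. Bhatt, \emph{Derived splinters in positive characteristic}, Compos. Math. \textbf{148} (2012).

\bibitem{Bh} B. Bhatt, \emph{Cohen-Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem{BIM} B. Bhatt, S. Iyengar and L. Ma, \emph{Regular rings and perfect(oid) algebras}, Comm. Algebra \textbf{47} (2019).

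\bibitem{Br} H. Brenner, \emph{Tight closure and projective bundles}, J. Algebra \textbf{265} (2003).

\bibitem{BH} W. Bruns and J. Herzog, \emph{Cohen-Macaulay rings}, Cambridge Univ. Press, 1993.

\bibitem{Di} G. Dietz, \emph{Big Cohen-Macaulay algebras and seeds}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem{DRG} G. Dietz and R. R.G., \emph{Big Cohen-Macaulay and seed algebras in equal characteristic zero via ultraproducts}, J. Commut. Algebra \textbf{11} (2019).

\bibitem{EMRS} N. Epstein, P. McDonald, R. R.G. and K. Schwede, \emph{Closure operations induced via resolutions of singularities in characteristic zero}, arXiv:2504.05554.

\bibitem{Ho} M. Hochster, \emph{Topics in the homological theory of modules over commutative rings}, CBMS Regional Conf. Ser. in Math. 24, Amer. Math. Soc., 1975.

\bibitem{HH92} M. Hochster and C. Huneke, \emph{Infinite integral extensions and big Cohen-Macaulay algebras}, Ann. of Math. \textbf{135} (1992).

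\bibitem{HH95} M. Hochster and C. Huneke, \emph{Applications of the existence of big Cohen-Macaulay algebras}, Adv. Math. \textbf{113} (1995).

\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{MSK} L. Ma and K. Schwede, \emph{A Kunz-type characterization of regular rings via alterations}, J. Pure Appl. Algebra \textbf{224} (2020).

\bibitem{MS} L. Ma and K. Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen-Macaulay algebras}, Duke Math. J. \textbf{170} (2021).

\bibitem{Mu} T. Murayama, \emph{Relative vanishing theorems for $\mathbf Q$-schemes}, Algebr. Geom. \textbf{12} (2025); arXiv:2101.10397.

\bibitem{Ro80} P. Roberts, \emph{Cohen-Macaulay complexes and an analytic proof of the new intersection conjecture}, J. Algebra \textbf{66} (1980).

\bibitem{Ro94} P. Roberts, \emph{A computation of local cohomology}, Contemp. Math. \textbf{159} (1994).

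\bibitem{RVS} S. Rodr\'iguez-Villalobos and K. Schwede, \emph{The Brian\c{c}on-Skoda theorem via weak functoriality of big Cohen-Macaulay algebras}, arXiv:2406.02433.

\bibitem{Sch} H. Schoutens, \emph{Canonical big Cohen-Macaulay algebras and rational singularities}, Illinois J. Math. \textbf{48} (2004); arXiv:math/0206250.

\bibitem{Schw} K. Schwede, \emph{Factoring maps to big Cohen-Macaulay algebras through blowups}, arXiv:2607.08965.

\bibitem{St} The Stacks Project Authors, \emph{The Stacks project}, stacks.math.columbia.edu.

\bibitem{Te} M. Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. \textbf{219} (2008).

\bibitem{Ya} T. Yamaguchi, \emph{Big Cohen-Macaulay test ideals in equal characteristic zero via ultraproducts}, arXiv:2207.04247.

\bibitem{ZS} O. Zariski and P. Samuel, \emph{Commutative algebra, Vol. II}, Van Nostrand, 1960.

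\end{thebibliography}

\end{document}
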